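\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Rm}{Remark}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}[Prop]{Lemma}
\newtheorem{Dfi}[Prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bP}{\vec\Phi}
\newcommand{\hf}{\tfrac12}
\newcommand{\thf}{\tfrac32}
\newcommand{\cY}{\mathcal Y}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\p}{\partial}

\begin{document}
\title{The Willmore Problem for Twisted Klein Bottles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We prove that Lawson's minimal Klein bottle $\tau_{1,2}$ minimizes the Willmore functional in its regular homotopy class. This establishes, in that class and with no symmetry assumption, a conjecture made by Kusner in 1989. As a consequence, the Lawson band has least Willmore energy among M\"obius bands spanning a great circle of $\Sp^3$, as conjectured by Bernstein and Ketover. To an immersed Klein bottle we attach an entire function of two variables, a determinant of its Dirac operator. Its growth measures the energy, while the topology prescribes its sign on certain real sets and forces a zero of high order. A residue identity on a family of auxiliary real curves shows that such a function cannot grow slowly.}

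\medskip
\noindent{\bf Math. Class.} 49Q10, 53A30, 53C42, 57R42, 14H70.

\section{Introduction}

The \emph{Willmore functional} of an immersion $\bP$ of a closed surface $\Sigma$ into $\R^3$ is
\[
W(\bP):=\int_\Sigma|\vec H|^2\,dvol_g ,
\]
where $\vec H$ is the average of the principal curvature vectors. Stereographic projection turns it into $\int_\Sigma(1+|\vec H|^2)\,dvol_g$, and this is the meaning of $W$ for surfaces in $\Sp^3$.

One would like to use $W$ to select a best surface in a given topological class. Mondino and Rivi\`ere \cite{MR} did this, with an added area term, for homotopy classes of spheres in a compact Riemannian manifold. Their representative may have branch points and may consist of several spheres. In $\R^3$ the natural classes are the \emph{regular homotopy classes} \cite{Pin}. The problem of finding the infimum of $W$ in each of them, and of deciding whether an immersion attains it, was posed by Kusner \cite{Kus}; see also \cite[Section 4]{MN2} and \cite{MR2}.

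Few cases are settled. Round spheres have energy $4\pi$, the Clifford torus is optimal by the theorem of Marques and Neves \cite{MN}, and the minimum for projective planes is $12\pi$ \cite{Bry,Kus2}. The last value comes from a triple point and the inequality of Li and Yau \cite{LY}. The existence theory of \cite{Sim,BaKu} works below $8\pi$, so it does not reach a class which contains no embedding.

This paper treats the class of Lawson's minimal Klein bottle \cite{Law}
\[
\tau_{1,2}(u,v)=(e^{2iu}\cos v,\ e^{iu}\sin v)\in\Sp^3,\qquad (u,v)\sim(u,v+2\pi)\sim(u+\pi,-v).
\]
Its energy is its area $8\pi\,\mathbf E(\sqrt3/2)\approx9.69\,\pi$. We call an immersed Klein bottle \emph{twisted} if, after reparametrization, it is regularly homotopic to $\tau_{1,2}$ or to its mirror image. Equivalently, the two M\"obius bands of which it is made have the same handedness (see Section \ref{Sec:Dirac}).

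\begin{Th}\label{Th:main}{\bf [Willmore inequality for twisted Klein bottles.]}
Every smooth twisted immersion $\bP$ of the Klein bottle into $\R^3$ or $\Sp^3$ satisfies
\[
W(\bP)\ \ge\ W(\tau_{1,2})=8\pi\,\mathbf E(\sqrt3/2).
\]
The inequality is strict unless $\bP$ induces the conformal class of $\tau_{1,2}$.\hfill$\Box$
\end{Th}

In particular the infimum in this class is attained by a smooth surface without branch points. Kusner \cite{Kus} proposed $\tau_{1,2}$ as the Klein bottle of least energy. The closest earlier result is due to Bernstein and Ketover \cite{BK}. They consider Klein bottles which contain a great circle and are invariant under Schwarz reflection in it. By a min-max argument they reduce Kusner's conjecture for these to conjectural characterizations of the \emph{Lawson band}, the half of $\tau_{1,2}$ bounded by a great circle. Theorem \ref{Th:main} covers all such Klein bottles, and it proves their Conjecture 4.

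\begin{Co}\label{Co:band}
Let $\bP$ be a $C^2$ immersion of the M\"obius band into $\Sp^3$ which maps the boundary onto a great circle. Then $W(\bP)\ge4\pi\,\mathbf E(\sqrt3/2)$, which is the area of the Lawson band. In particular the Lawson band has least area among minimal M\"obius bands spanning a great circle.\hfill$\Box$
\end{Co}

\begin{Rm}
Kusner's conjecture is often quoted for all Klein bottles in $\Sp^3$. We assert nothing about the untwisted ones. In the equality case we determine the conformal class, but we do not prove that $\bP$ is a M\"obius image of $\tau_{1,2}$.\hfill$\Box$
\end{Rm}

\begin{Rm}
Ni and Wang recently proved the Willmore conjecture for tori in every codimension \cite{NW}, and have also studied Klein bottles \cite{NW2}. An estimate insensitive to the codimension cannot give Theorem \ref{Th:main}, because $\R^4$ contains Klein bottles with $W<8\pi$ \cite{BHM}.\hfill$\Box$
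\end{Rm}

Let us describe the proof. A conformal immersion is given by a spinor in the kernel of a Dirac operator $D-U$, and $W$ is the integral of $U^2$. In Section \ref{Sec:Dirac} we regard the determinant $\Theta$ of $D-U$ as a function of the Bloch parameters. Compared with the determinant of $D$, it grows like a power with exponent $W/\pi$. The quaternionic structure and the glide reflection fix its sign on a real set $\mathcal S$, and the fact that the surface closes up gives it a zero of high order.

In Section \ref{Sec:Models} we introduce real curves of genus $0$ or $1$, called \emph{models}, each with a modulus $\mu$ and a weight $w$. In Section \ref{Sec:Res} we restrict $\Theta$ to a model and form a differential whose poles lie over $\mathcal S$ and all contribute with the same sign. The residue theorem then gives $W\ge2\pi w$. In Section \ref{Sec:Exist} we construct models for all but countably many conformal classes, and show that $w$ increases as the class moves away from that of $\tau_{1,2}$. Section \ref{Sec:Proof} concludes. Two technical lemmas are proved in the Appendix.

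Several ideas are borrowed. The study of $W$ through the spectral curve of $D-U$ is due to Taimanov \cite{Tai} and Schmidt \cite{Sch}; see also \cite{BLPP}. Schmidt's approach to tori already uses the quaternionic involution of the curve and the singularity caused by the closing conditions. The slit domains are of the kind used by Marchenko and Ostrovskii \cite{MO}, and the differential in Lemma \ref{Lm:var} comes from Whitham theory \cite{Kri,GS}. The use of signs in an Euler--Jacobi residue formula goes back to Petrovsky \cite{Pet}.

\begin{center}{\bf Notations and conventions}\end{center}
$\mathbf K(k)$ and $\mathbf E(k)$ are the complete elliptic integrals of modulus $k$. The quaternion units are $e_1,e_2,e_3$, and $\R^3=\im\mathbb H$. Given $\mu>0$ and $(K,L)\in\C^2$ we write
\[
X=\cos2\pi K,\quad Y=\cos2\pi L,\quad a=\mu K-iL,\quad b=\mu K+iL,\quad \Lambda=\mu\Z+i\Z .
\]
Functions of $(X,Y)$ are identified with functions which are even and $1$-periodic in each of $K$ and $L$. We put $\delta=\frac14\min(\mu,1)$. The boundary of the rectangle $|\re b|\le(N+\hf)\mu$, $|\im b|\le N+\hf$ is denoted by $R_N$.

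\section{The Dirac operator of a Klein bottle and its determinant}\label{Sec:Dirac}

Every conformal Klein bottle is the quotient $\mathbb K_\mu$ of $\R^2$ by the group generated by
\[
t(x,y)=(x+2\pi/\mu,\,y),\qquad \gamma(x,y)=(-x,\,y+\pi),
\]
for a unique modulus $\mu>0$. It is doubly covered by the torus $T_\mu=\R^2/\langle t,\gamma^2\rangle$.

Let $\bP:\mathbb K_\mu\to\R^3$ be a conformal immersion. Lifting its frame we find $\psi:\R^2\to\mathbb H\setminus\{0\}$, unique up to sign, with $d\bP=\bar\psi\,(e_1dx+e_2dy)\,\psi$. This form is closed exactly when
\[
D\psi=U\psi,\qquad D:=e_2\p_x-e_1\p_y,
\]
for a real function $U$. Then $\Delta\bP=-2U\bar\psi e_3\psi$, so that $U^2dx\,dy=|\vec H|^2dvol_g$. The invariance of $\bP$ gives $U\circ t=U$, $U\circ\gamma=-U$ and
\[
\psi\circ\gamma=\varepsilon_0\,e_2\psi,\qquad \psi\circ(t\gamma)=\varepsilon_1\,e_2\psi,\qquad \varepsilon_0,\varepsilon_1\in\{\pm1\}.
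\]
Each sign depends only on the frame along one of the two one-sided curves $x=0$ and $x=\pi/\mu$, and measures the handedness of the M\"obius band around it. The signs are invariant under regular homotopy, and they classify immersions up to regular homotopy \cite{Hir,Pin}. Passing to $-\bP$ replaces $\psi$ by $e_3\psi$ and reverses both. The reflection $s(x,y)=(\pi/\mu-x,y)$ exchanges them, since the spinor of $\bP\circ s$ is $e_2\,\psi\circ s$ and $s\gamma s=t\gamma$. Therefore
\begin{equation}\label{eq:refl}
\varepsilon_0=\varepsilon_1\quad\text{whenever $\bP\circ s$ and $\bP$ differ by a rotation of $\Sp^3$.}
\end{equation}
This applies to $\tau_{1,2}$. Hence $\bP$ is twisted if and only if $\varepsilon_0=\varepsilon_1$, and in that case
\begin{equation}\label{eq:spin}
\psi(x+2\pi/\mu,y)=\psi(x,y),\qquad\psi(x,y+2\pi)=-\psi(x,y).
\end{equation}

We view $\mathbb H$ as $\C^2$, with $i$ acting by right multiplication by $e_1$. Right multiplication by $e_2$ is an antilinear map $J$ which commutes with $D-U$ and satisfies $J^2=-1$. The \emph{Bloch space} of $(K,L)$ is spanned by the $\C^2$-valued modes $e^{i(\mu(K+m)x+(L+n)y)}$, $m,n\in\Z$. We index them by $\xi=\mu m+in\in\Lambda$. In a suitable basis of $\C^2$, the operator $D$ acts on the mode $\xi$ by
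$\left(\begin{smallmatrix}0&a+\bar\xi\\ b+\xi&0\end{smallmatrix}\right)$.
As determinant of $D$ we take
\[
F:=e^{-2\pi\mu K^2}(\cosh2\pi\mu K-Y)\prod_{n\ge1}\frac{(\cosh2\pi\mu(n+K)-Y)(\cosh2\pi\mu(n-K)-Y)}{\cosh^22\pi\mu n}.
\]
This is a real entire function of $(X,Y)$ which vanishes simply along the lines $a\in\Lambda$ and $b\in\Lambda$.

In the real $(X,Y)$-plane consider the four quadrants $\{\pm X\ge1,\ \pm Y\ge1\}$. Let $\mathcal S^-=\{X\ge1,\,Y\ge1\}$. Let $\mathcal S^+$ be the union of the other three quadrants, the lines $X=-1$ and $Y=-1$, and the segment $\{|X|\le1,\,Y=1\}$. Put $\mathcal S=\mathcal S^+\cup\mathcal S^-$. Pairing complex conjugate factors one sees that $\pm F\ge0$ on $\mathcal S^\pm$, and that $F\ge0$ on the whole half-plane $Y\le-1$.

\begin{Dfi}
A real entire function $\Theta(X,Y)\not\equiv0$ is \emph{admissible}, with modulus $\mu$ and weight $w$, if
\begin{itemize}
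\item[(A1)] $\pm\Theta\ge0$ on $\mathcal S^\pm$;
\item[(A2)] $\Theta=O(|X-1|^4+|Y+1|^2)$ at the point $\kappa:=(1,-1)$;
\item[(A3)] for each $\epsilon>0$ and all large $N$ we have $|\Theta|\le C_\epsilon N^{2w}|F|$ when $b\in R_N$ and $\epsilon/N\le|a|\le\delta$.\hfill$\Box$
\end{itemize}
\end{Dfi}

Let $B_N\subset\Lambda$ be boxes whose sides are at bounded distance from those of $\{|m|,|n|\le N\}$, and let $P_N$ be the projection onto the corresponding modes.

\begin{Lm}\label{Lm:det}
Let $U$ be a smooth real function on $T_\mu$, let $c$ be the mean of $U^2$, and put $w=\pi c/\mu$. Off $\{F=0\}$ the limit
\begin{equation}\label{eq:Xi}
\Xi:=\lim_{N\to\infty}\frac{\det P_N(D-U)P_N}{\det P_NDP_N}\ \exp\sum_{\xi\in B_N}\frac c{1+|\xi|^2}
\end{equation}
exists and does not depend on the boxes. The function $\Theta_U:=F\,\Xi$ is entire and periodic in $(K,L)$ and satisfies (A3). For $b\in R_N$, $|a|=\delta$ and $N$ large, $|\Xi|$ is comparable to $N^{2w}$.\hfill$\Box$
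\end{Lm}

\begin{proof}
Let $\mathbf a,\mathbf b$ be the diagonal operators $a+\bar\xi$ and $b+\xi$ on $\ell^2(\Lambda)$. Their inverses are in the Schatten class $S_4$, so $M=U\mathbf b^{-1}U\mathbf a^{-1}$ is Hilbert--Schmidt. The quotient in \eqref{eq:Xi} is $\det(1-M_N)$, where $M_N$ is obtained by replacing $U$ with $P_NUP_N$. We have $M_N\to M$ in $S_2$ and
\[
M_{\xi\xi}=\sum_{\xi'}\frac{|\hat U(\xi')|^2}{(b+\xi+\xi')(a+\bar\xi)}=\frac c{|\xi|^2}+O(|\xi|^{-3}).
\]
Also $\operatorname{tr}M_N-\sum_{B_N}M_{\xi\xi}=O(1/N)$, because $\hat U$ decays rapidly. Hence, with the regularized determinant $\det_2$ of \cite[Chapter 9]{BSim},
\[
\Xi={\det}_2(1-M)\,\exp\sum_\xi\Big(\frac c{1+|\xi|^2}-M_{\xi\xi}\Big).
\]
Independence of the boxes gives periodicity. After multiplication by $F$ the approximants are entire, so by the maximum principle they converge everywhere.

Let $(a,b)$ be as in (A3). The column $\xi=0$ of $M$ has norm at most $C/|ab|\le C_\epsilon$, and the rest of $M$ is bounded in $S_2$. Thus $\det_2(1-M)$ and $M_{00}$ are bounded. If $|a|=\delta$, then $\mathbf b^{-1}\to0$ strongly as $N\to\infty$, so $M\to0$ in $S_2$ and $\det_2(1-M)\to1$. Finally, comparison with an integral gives, for $\operatorname{dist}(b',\Lambda)\ge\delta$,
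\[
\sum_{\xi\ne0}\Big(\frac1{1+|\xi|^2}-\frac1{(b'+\xi)(a+\bar\xi)}\Big)=\frac{2\pi}\mu\log(2+|b'|)+O(1).
\]
Take $b'=b+\xi'$ and sum against $|\hat U(\xi')|^2$. The exponential factor is then comparable to $N^{2\pi c/\mu}$.
\end{proof}

\begin{Prop}\label{Prop:adm}
If $\bP:\mathbb K_\mu\to\R^3$ is a twisted conformal immersion, then $\Theta_U$ is admissible with modulus $\mu$ and weight $W(\bP)/2\pi$.\hfill$\Box$
\end{Prop}

\begin{proof}
The torus $T_\mu$ has area $4\pi^2/\mu$ and $\int_{T_\mu}U^2=2W(\bP)$, which gives the weight. The linear operator $\mathcal G\phi=e_2^{-1}\,\phi\circ\gamma$ commutes with $J$ and anticommutes with both $D$ and $U$. The maps $\mathcal G$, $J$ and the passage to the adjoint send $(K,L)$ to $(-K,L)$, $(-\bar K,-\bar L)$ and $(\bar K,\bar L)$ respectively. Hence $\Theta_U$ is a real function of $(X,Y)$.

\medskip
\emph{Step 1: signs.} We show that $\Xi\ge0$ on four sets. In each case we choose boxes invariant under the relevant symmetry and apply the same argument to $D-U$ and to $D$. Recall that a matrix commuting with an antilinear map of square $-1$ has non-negative determinant.
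\begin{itemize}
\item If $\re K,\re L\in\hf\Z$, then $J$ preserves the Bloch space, and both determinants are non-negative.
\item If $K\in\R$ and $\re L=\hf$, then $J\mathcal G$ preserves the Bloch space and commutes with $i(D-U)$. Its square is the negative number $e^{2\pi iL}$, so the same argument applies.
\item If $K=\hf$ and $L\in\R$, the operator is Hermitian and anticommutes with $\mathcal G$. Its spectrum is symmetric, so the sign of the determinant depends only on the dimension.
\item If $K\in\R$ and $L=0$, the same holds with $J\mathcal G$ in place of $\mathcal G$.
\end{itemize}
This proves (A1). It also shows that $\Theta_U\ge0$ on the half-plane $Y\le-1$.

\medskip
\emph{Step 2: the zero at $\kappa$.} Write $L=\hf+\lambda$. On the space of functions satisfying \eqref{eq:spin}, the Bloch operator is conjugate to $D-U+i\mu Ke_2-i\lambda e_1$. Since $F(\kappa)\neq0$, the determinant $\Theta_U$ is near $\kappa$ a unit times the product of the small eigenvalues of this operator.

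On this space $\mathcal G^2=1$, and $D-U$ exchanges the two eigenspaces of $\mathcal G$. As a map from one to the other it has index zero, because $D$ is invertible. So $\ker(D-U)=E\oplus E'$, where $E\ni\psi$ and $E'$ are the intersections with the two eigenspaces, and they have the same quaternionic dimension. The kernel therefore has complex dimension at least $4$, and $\Theta_U=O(\lambda^4)$ on $K=0$.

We claim that $\Theta_U=O(K^6)$ on $\lambda=0$. This is clear if the kernel has complex dimension at least $8$. Otherwise $E=\psi\mathbb H$. Multiplication by $e_2$ commutes with $\mathcal G$, and
\[
\int_{T_\mu}\bar\psi e_2\psi=\int_{T_\mu}\p_y\bP=0 .
\]
So the compression of $e_2$ to the kernel annihilates $E$. Two of the four small eigenvalues are thus $O(K^2)$, which proves the claim.

Now $\Theta_U$ is a power series in $K^2$ and $\lambda^2$. By Step 1 it is non-negative for $\lambda^2\le0$ and $K^2$ of either sign. Hence the coefficient of $K^6$ vanishes. Taking $\lambda^2=-|K|^3$, we see that the coefficient of $K^2\lambda^2$ vanishes too. This is (A2).
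\end{proof}

\section{Model curves}\label{Sec:Models}

Let $A=\{r<|\zeta|<1\}$ with $0\le r<1$. We call $H=\{|\zeta|=r\}$ the \emph{hole}; it is a point if $r=0$. Mark four points $P_3=e^{-i\beta}$, $P_1=e^{i\beta}$, $O$, $\infty$ on the unit circle, in counterclockwise order. They bound the arcs
\[
I=(P_3,P_1)\ni1,\qquad I_1=(P_1,O),\qquad I_0=(O,\infty),\qquad I_3=(\infty,P_3).
\]
The segments $\Gamma=[r,1]$ and $-\Gamma$ divide $A$ into an upper half $A_1$ and a lower half $A_3$.

\begin{Dfi}
A \emph{model} with modulus $\mu>0$ and weight $w$ consists of such data and of two holomorphic functions $K,L$ on $A\setminus\Gamma$. These are continuous up to the boundary of the cut domain, except at $\infty$, and satisfy the following conditions.
\begin{itemize}
\item[(M1)] $K$ is real on $I\cup I_0$, $\re K=1$ on $I_1$ and $\re K=0$ on $I_3$. $L$ is real on $I_3\cup I\cup I_1$ and $\re L=0$ on $I_0$. Moreover $L(P_1)=\hf$ and $L(P_3)=\thf$.
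\item[(M2)] $K$ maps a neighbourhood of $\infty$ conformally onto a neighbourhood of infinity in the first quadrant, and there
\[
L=-i\mu K+\frac{iw}{2\pi K}+O(K^{-3}).
\]
\item[(M3)] Put $(V,T,x_*)=(K,\,L-1,\,1)$ for a model of the \emph{first kind}, and $(V,T,x_*)=(L,\,K-\hf,\,\thf)$ for one of the \emph{second kind}. Then $V$ is holomorphic across $\Gamma$, while the continuation of $T$ across $\Gamma$ is $-T$. On $H$, the function $T$ is real and $\re V$ is a constant $\varrho$.
\item[(M4)] $\varrho\le x_*$, with equality if $r>0$.
\end{itemize}
The model is \emph{exceptional} if $r=0$ and $\varrho=x_*$, and \emph{regular} otherwise.\hfill$\Box$
\end{Dfi}

Let $\cY$ be the Schottky double of $\bar A$. It has genus $g=0$ if $r=0$ and $g=1$ if $r>0$. The functions $X,Y$ are single valued on $A$ and real on the boundary, so they extend holomorphically to $\cY\setminus\{\infty\}$. A local parameter at $\infty$ is $K^{-2}$.

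\begin{Lm}\label{Lm:zeros}
Assume (M1)--(M3).
\begin{itemize}
\item[(i)] $dK$ has a zero on $I_1$, and $dT$ has a zero $p\in I$. If $r>0$, then $dV$ has two zeros and $dT$ has one zero on $H$. These zeros are simple, and $dK$, $dL$ have no others.
\item[(ii)] The set $\{\im T=0\}\cap A$ is a single arc $\mathcal N$ from $p$ to $H$. We have $0<|T|<\hf$ on $I\cup\mathcal N$, and $|T|<\hf$ on $H$. The function $T$ vanishes at exactly one point of $H$.\hfill$\Box$
\end{itemize}
\end{Lm}

\begin{proof}
(i) The listed zeros exist by Rolle's theorem. Indeed $\im K$ vanishes at both ends of $I_1$, the continuous branch of $T$ on $I$ has equal end values, and $\im V$ and $|T|$ have extrema on $H$.

The quadratic differentials $dK^2$ and $dL^2$ are meromorphic on $\cY$, of degree $4g-4$. Both have a triple pole at $\infty$ and at most a simple pole at $O$. In addition $dK^2$ has at most simple poles at $P_1$ and $P_3$. If $r=0$, then $dT^2$ has at most simple poles at $H$ and its mirror image. The listed zeros exhaust the degree. So there are no others, and all these poles are present.

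(ii) By (i), $\{\im T=0\}$ is a smooth curve in $A$ along which $T$ is strictly monotone. It has no closed component, since $T^2$ would have a non-zero maximum there. Its only possible ends are $p$ and either the point $H$ or the zero of $dT$ on $H$, and exactly one arc issues from each. This gives $\mathcal N$.

The function $|T|$ increases as $\mathcal N$ leaves $H$. This is clear if $r=0$. If $r>0$, it holds because $\mathcal N$ starts at the non-degenerate maximum of $|T|$ on $H$. So $|T|$ increases along $\mathcal N$ up to $p$, and therefore has at $p$ a non-zero local minimum along $I$. The remaining claims follow from (i).
\end{proof}

In particular $K\ge1$ and $\im L<0$ on $I_0$, and $0<K<1$ on $I$. Since $K-1$ behaves like a square root at $P_1$,
\begin{equation}\label{eq:P1}
\re K\le1\quad\text{near }P_1 .
\end{equation}

By the argument principle, $V$ maps $A$ conformally onto a quadrant in $\{\re V>0\}$ from which the point or vertical slit $V(H)$ is removed. For the first kind the vertical slit $V(I_1)$ is removed too. Regard $v=|\im T|$ as a function of $V$ and extend it evenly across the real axis. It is subharmonic on the right half-plane and vanishes on the imaginary axis. Its Riesz measure $\nu=\Delta v$ is carried by $\{v=0\}$. The mass of $\nu$ is a total variation of $T$, and it is at most $3$ by Lemma \ref{Lm:zeros}. Put $m=\mu$ for the first kind and $m=1/\mu$ for the second. Then (M2) gives
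\begin{equation}\label{eq:Riesz}
v(z)=m\re z-\frac1{2\pi}\int\log\Big|\frac{z+\bar z'}{z-z'}\Big|\,d\nu(z'),\qquad w=2\int\re z'\,d\nu(z')>0 .
\end{equation}

\begin{Lm}\label{Lm:cut}
For a model of the first kind, $\infty$ lies on the open lower half circle, $\varrho>\hf$, and $\hf<\re K<1$ on $\Gamma\setminus H$. For a model of the second kind, $\infty$ lies on the open upper half circle, $\varrho>1$, and $0<|\re T|<\hf$ on $\Gamma\setminus H$.\hfill$\Box$
\end{Lm}

\begin{proof}
We compare values at $\zeta$ and $\bar\zeta$, and use the maximum principle and Hopf's lemma. By (M2), each function $f$ below satisfies $\liminf f\ge0$ at its singular boundary points.

\medskip
\emph{First kind.} Suppose that $\infty$ lies on the closed upper half circle. On $A_1$ let $f=\im L(\bar\zeta)-\im L(\zeta)$. It has zero normal derivative on $\Gamma$, is positive on $I_0$, and vanishes on the rest of the boundary. So $f>0$, and its flux through $I\cap\p A_1$ is non-zero. But this flux is, up to sign, the increment of the continuous branch of $T$ along $I$, which is zero. This locates $\infty$.

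Now let $f=\re K(\zeta)+\re K(\bar\zeta)$ on $A$. It has zero normal derivative on $I$. On the rest of the unit circle $f\ge1$, because one of $\zeta,\bar\zeta$ lies in the closure of $I_1\cup I_0$. On $H$ it is constant with zero flux. Hence $f>1$ on $A\cup I\cup H$, which gives both lower bounds.

For the upper bound, follow the upper half circle from $1$ to $-1$. As $K$ is monotone on $I_0$, we have $f<2$ on an initial arc containing $I\cap\p A_1$, and $f\ge2$ on the remaining final arc. Recall that $f=2\varrho\le2$ on $H$, with equality if $r>0$. Since $f$ has zero normal derivative on $\pm\Gamma$, each component of $\{f<2\}$ in $A_1$ reaches the initial arc, and each component of $\{f>2\}$ reaches the final arc. As $f$ is non-constant with zero flux through $H$, a path in $\{f<2\}$ joins $H$ to the initial arc. If $f\ge2$ at a point of $\Gamma\setminus H$, then a path in $\{f>2\}$ joins that point to the final arc. The two paths would cross, which is impossible.

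\medskip
\emph{Second kind.} Suppose that $\infty$ lies on the closed lower half circle. On $A\setminus\Gamma$ let $f=\re T(\zeta)+\re T(\bar\zeta)$. It vanishes on $\Gamma$, has zero normal derivative on $I\cup H$, and is non-negative on the rest of the boundary. So $f>0$, and its flux through one side of $\Gamma$ is non-zero. But the conjugate function $\im T(\zeta)-\im T(\bar\zeta)$ vanishes at both ends of $\Gamma$. This locates $\infty$.

If $r=0$, then $u=L^2$ maps the disc onto a half-plane. The diameter $[-1,1]$ becomes a hyperbolic geodesic which is orthogonal to the geodesic from $\frac14$ to $\frac94$ and separates $\frac94$ from $\infty$. It therefore lies in $\re u>\frac54$, and $\varrho>1$ follows.

Finally let $f=\re T(\zeta)-\re T(\bar\zeta)$ on $A_1$, so that $f=2\re T$ on $\Gamma$. It has zero normal derivative on $\Gamma\cup H\cup I$. It satisfies $0<f<1$ on $I$, $f=1$ on $I_1$, $f\ge1$ on $I_0$, and $f=0$ on the rest of $\p A_1$ outside $\Gamma\cup H$. Hence $f>0$ on $\Gamma\setminus H$. If $f\ge1$ at a point of $\Gamma$, a path in $\{f>1\}$ joins that point to $I_0$. The minimum principle then gives $f\ge1$ in the region cut off by this path which contains $I\cap\p A_1$. This is a contradiction.
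\end{proof}

We need one more function. Let $G$ be a conformal map of $A_1$ onto the first quadrant which sends $P_1$ to infinity and $\zeta=r$ to $0$. Extend it to $A\setminus\Gamma$ by $G(\bar\zeta)=-\overline{G(\zeta)}$. Like $T$, it changes sign across $\Gamma$. It satisfies
\begin{equation}\label{eq:G}
\im G>0\ \text{ in }A\setminus\Gamma,\qquad G>0\ \text{ on }I\cap\p A_1,\qquad G<0\ \text{ on }I\cap\p A_3 .
\end{equation}
On $H\setminus\Gamma$, and on the unit circle outside $\bar I$, we have $G=i|G|\ne0$. Along the unit circle $|G|$ decreases, with non-zero derivative, as one moves from $P_1$ or $P_3$ towards $-1$.

\section{Comparison via the residue theorem}\label{Sec:Res}

The aim of this section is the following result.

\begin{Prop}\label{Prop:comp}
Consider a regular model with modulus $\mu$ and weight $w$. Then there is an admissible function with modulus $\mu$ and weight $w$, and there is none with modulus $\mu$ and smaller weight.\hfill$\Box$
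\end{Prop}

Near $\infty$ the model is a graph $a=a_0(b)=c/b+O(b^{-3})$, with $c=\mu w/\pi>0$. Let $\cY_N\subset\cY\setminus\{\infty\}$ be the compact part bounded by the loop $b\in R_N$. The next lemma is proved in the Appendix.

\begin{Lm}\label{Lm:def}
The map $(X,Y):\cY\setminus\{\infty\}\to\C^2$ is the normalization of the reduced zero divisor of a real entire function $\Theta_0$. For large $N$:
\begin{itemize}
\item[(i)] if $b\in R_N$ and $|a|\le\delta$, then $\Theta_0/F=(1-a_0(b)/a)\,\Upsilon$, where $|\Upsilon|$ is comparable to $N^{2w}$;
\item[(ii)] the differential $\omega=dX/\p_Y\Theta_0=-dY/\p_X\Theta_0$ has exactly $2N^2-2g$ poles in $\cY_N$, counted with multiplicity.\hfill$\Box$
\end{itemize}
\end{Lm}

We recall some classical facts about $\omega$ \cite[Chapter IV]{Ser}. It has no zeros, and its poles are exactly the points lying over singular points of the curve. The order of the pole on a branch is at least the sum of its intersection numbers with the other branches, with equality only for a smooth branch.

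\begin{Lm}\label{Lm:sing}
The curve of a regular model has only the following singularities.
\begin{itemize}
\item[(i)] At $\kappa$ there are two smooth branches, through $P_1$ and $P_3$. Both are tangent to $Y=-1$, and $\omega$ has a double pole on each.
\item[(ii)] There are ordinary nodes in the open quadrants of $\mathcal S$. Each identifies a point of $A\setminus\Gamma$ with its mirror image. At that point $\re K,\re L\in\hf\Z$ and $\im(dL/dK)<0$.
\end{itemize}
Moreover $x_*-\hf<\re V<x_*$ on $\mathcal N\cup\{p\}$. If $r>0$, the zero of $T$ on $H$ is not on $\Gamma$, and $\im(dL/dK)<0$ there.\hfill$\Box$
\end{Lm}

\begin{proof}
Consider $\Pi=(\re K,\re L)$ on the topological disc $(A\setminus\Gamma)\cap\cY_N$. Its Jacobian has the sign of $-\im(dL/dK)$, which is positive near $\infty$. The image of the boundary runs down the vertical axis to $(0,\thf)$ and follows a path $\mathfrak c$ to $(1,\hf)$. It then descends to $(1,0)$ and runs along the horizontal axis. It closes up near two sides of the square of side $\frac N2+\frac14$.

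The path $\mathfrak c$ is the image of $I$, of $H$ and of the two sides of $\Gamma$. By Lemmas \ref{Lm:zeros} and \ref{Lm:cut} it lies in the strip $0\le\re K\le1$. It meets the line $\re K=\hf$ exactly once, at a height in $(1,\thf]$. Apart from its ends, it contains a point of $(\hf\Z)^2$ only if $r>0$. That point is $q=(1,1)$ for the first kind and $q=(\hf,\thf)$ for the second, and it is the image of the zero of $T$ on $H$.

Consider the $N^2$ points $(\frac j2,\frac k2)$ with $1\le j,k\le N$. Discard $(\hf,\hf)$, $(\hf,1)$ and, if $r>0$, $q$. Each remaining point is a limit of regular values at which $\Pi$ has degree one. It therefore has a preimage with $\im(dL/dK)\le0$, and this preimage is interior. For $(1,\hf)$ we see this by approaching from $\re K>1$ and using \eqref{eq:P1}.

At each of these $N^2-2-g$ preimages, $\im K$ and $\im L$ are non-zero by Lemma \ref{Lm:zeros}(ii). So $X$ and $Y$ are real with $|X|,|Y|>1$. The point and its mirror image have the same image in $\C^2$, and both are poles of $\omega$. Next, $Y+1$ vanishes to second order at $P_1$ and $P_3$, while $X-1$ vanishes simply. Each of these two points is thus a pole of order at least two.

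We have found $2(N^2-2-g)+4=2N^2-2g$ poles. By Lemma \ref{Lm:def} there are no others, and none has higher order. This proves (i) and (ii); the inequality in (ii) is strict because the two branches are transversal.

A point of $\mathcal N$ with $\re V\in\hf\Z$ would give a further singularity. So would the condition $V(p)\in\hf\Z$, since then $dX=dY=0$ at $p$. As $\mathcal N$ joins $p$, where $V<x_*$, to $H$, where $\varrho>x_*-\hf$, the assertion on $\mathcal N$ follows.

Let $r>0$ and let $\zeta_0\in H$ be the zero of $T$. Then $dV(\zeta_0)\ne0$, for otherwise $dX=dY=0$ there. Approach $q$ by regular values with $\re V>x_*$. The degree there is one, and preimages with positive Jacobian can only accumulate at $\zeta_0$. Hence $\re V>x_*$ at all points of $A$ near $\zeta_0$, and $\im(dL/dK)\le0$ at $\zeta_0$. For the first kind, $\zeta_0\notin\Gamma$ then follows from Lemma \ref{Lm:cut}. For the second kind it holds because the last function $f$ in the proof of that lemma is also positive at the corner $\zeta=r$, where two Neumann sides meet. Finally $dL/dK$ is imaginary and non-zero at $\zeta_0$, so the inequality is strict.
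\end{proof}

\noindent{\bf Proof of Proposition \ref{Prop:comp}.}
\emph{Step 1: one of $\pm\Theta_0$ is admissible.} Conditions (A2) and (A3) follow from Lemma \ref{Lm:sing}(i) and Lemma \ref{Lm:def}(i). The real zeros of $\Theta_0$ are the nodes, which are isolated, and the image of the real locus of $\cY$. This image avoids the open quadrants, so $\Theta_0$ keeps its sign in each of them. It touches the lines $X=-1$ and $Y=\pm1$ without crossing them, except at $O$, where it crosses $Y=1$ transversally at $(1,1)$. So the only sign change of $\Theta_0$ along these three lines occurs at $(1,1)$. After a change of sign we may assume (A1).

\medskip
\emph{Step 2: the differential.} Suppose that $\Theta$ is admissible with weight $w'<w$. The function
\[
h=\frac G{\sin2\pi K\,\sin2\pi L}
\]
is single valued on $A$ and real on the boundary, so it is meromorphic on $\cY\setminus\{\infty\}$. Put $\eta=\Theta\,h\,\omega$. Near $\infty$ this is a constant multiple of $G\,\Theta\,db/\p_a\Theta_0$. By (A3) and Lemma \ref{Lm:def}(i),
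\begin{equation}\label{eq:decay}
|\eta|\le CN^{2(w'-w)-1}|db|\quad\text{on }\p\cY_N .
\end{equation}
Hence the sum of the residues of $\eta$ in $\cY_N$ tends to zero.

At $P_1$ and $P_3$, both $h$ and $\omega$ have double poles, while $\Theta$ vanishes to order four by (A2). At $O$, the function $h$ has a simple pole, while $\Theta(1,1)=0$ because $(1,1)\in\mathcal S^+\cap\mathcal S^-$. So $\eta$ is regular at these three points. The remaining poles are at most simple. They lie over the nodes and over the points where the real locus touches $X=\pm1$ or $Y=\pm1$. We now show that all their contributions are non-negative.

\medskip
\emph{Step 3: nodes.} Let $s=dY/dX$ on the branch in $A$. The quadratic part of $\Theta_0$ at the node is $C\,|\Delta Y-s\Delta X|^2$ for real increments, and $\Theta/C\ge0$ by (A1). Both sines are purely imaginary there. The two conjugate residues add up to
\[
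\frac\Theta C\,\frac{\im h}{\im s}=\frac\Theta C\ \frac{\im G}{\sin^2(2\pi L)\,\im(dL/dK)} .
\]
The last fraction is strictly positive by \eqref{eq:G} and Lemma \ref{Lm:sing}(ii).

\medskip
\emph{Step 4: tangencies.} At a tangency with $X=\pm1$, respectively with $Y=\pm1$, the residue is
\begin{equation}\label{eq:tang}
\frac{\Theta}{X\p_X\Theta_0}\cdot G\frac{dL}{dK},\qquad\text{respectively}\qquad\frac{\Theta}{Y\p_Y\Theta_0}\cdot\Big(-G\frac{dK}{dL}\Big).
\end{equation}
All tangencies are listed below, and near each of them the tangent line lies in $\mathcal S$. The curve lies on the side $|X|\le1$, respectively $|Y|\le1$. So the denominator has the sign which $\Theta_0$ has on the tangent line, and the first factor is non-negative. The second factor is positive in every case:
\begin{itemize}
\item On $I_0$, on $I_3$, and at the zero of $T$ on $H$ if $r>0$, we have $G=i|G|$ and $dL/dK=-i|dL/dK|$. This follows from (M2) and Lemmas \ref{Lm:zeros} and \ref{Lm:sing}.
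\item For the first kind, the only other tangency is the point $K=\hf$ of $I$. By Lemma \ref{Lm:sing} it lies between $P_3$ and $p$. The function $G\,dL/dK$ is continuous on $I$ and vanishes only at $p$. It is positive near $P_3$, where both factors are negative.
\item For the second kind, the only other tangency is the point $L=1$ of $I$. It lies between $p$ and $P_1$. The function $-G\,dK/dL$ is continuous on $I$ and vanishes only at $p$. It is positive near $P_1$, where $G>0$ and $dK/dL<0$.
\end{itemize}

\emph{Step 5: conclusion.} The contributions are non-negative and their partial sums tend to zero. Hence $\Theta$ vanishes at all these points, and $\eta$ has no poles on $\cY\setminus\{\infty\}$. By \eqref{eq:decay} it is holomorphic at $\infty$ too. If $g=0$ this gives $\eta=0$. If $g=1$, then $\eta$ vanishes at $\zeta=r$ together with $G$, so again $\eta=0$.

Thus $\Theta/\Theta_0$ is entire. For $|a|=\delta$ it is $O(N^{2(w'-w)})$ on $R_N$, so it vanishes for all $b$ by the maximum principle. Hence $\Theta\equiv0$, a contradiction.\hfill$\Box$

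\section{Existence of models and monotonicity of the weight}\label{Sec:Exist}

\subsection{The curve of Lawson's Klein bottle}

Both families of models start from a configuration without hole. On the lower half $u$-plane put $O=0$, $P_1=\frac14$, $P_3=\frac94$ and
\[
L=\sqrt u,\qquad K_0(u)=\frac1{\mu_0}\int_u^{9/4}\frac{(s-s_0)\,ds}{2\sqrt{s(s-\frac14)(\frac94-s)}} .
\]
Write $\mathbf K,\mathbf E$ for the integrals of modulus $\frac13$. The condition $K_0(0)=K_0(\frac14)$ gives $s_0=\frac94(1-\mathbf E/\mathbf K)\in(0,\frac14)$. By Legendre's relation, the condition $K_0(\frac14)=1$ gives $\mu_0=3\pi/(4\mathbf K)$. Then (M1) and (M2) hold, with weight $w_0=2\pi(\frac54-s_0)/\mu_0$. Landen's transformation yields
\begin{equation}\label{eq:Lawson}
\frac{2\pi}{\mu_0}=2\,\mathbf K(\sqrt3/2),\qquad w_0=6\mathbf E-\tfrac83\mathbf K=4\,\mathbf E(\sqrt3/2).
\end{equation}
The metric of $\tau_{1,2}$ is $(1+3\cos^2v)\,du^2+dv^2$. So $\mu_0$ is its modulus, and $2\pi w_0=W(\tau_{1,2})$.

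On $[\frac14,\frac94]$ the function $K_0$ decreases from $1$ to $0$. Since $(s-s_0)/\sqrt s$ is increasing, $K_0(\frac54)>\hf$. In particular
\begin{equation}\label{eq:K01}
\hf<K_0(1)<1 .
\end{equation}

\subsection{A priori estimates}

\begin{Lm}\label{Lm:var}
Along a smooth family of regular models of fixed kind and genus we have $dw=\chi\,d\mu$, where $\chi<0$ for the first kind and $\chi>0$ for the second.\hfill$\Box$
\end{Lm}

\begin{proof}
Let a dot denote the derivative along the family. The form $G(\dot K\,dL-\dot L\,dK)$ does not depend on the local coordinate which is held fixed. The constants in (M1), (M3) and (M4) do not vary, so it extends by reflection to a meromorphic form on $\cY$.

It is regular at $O$, and at $H$ if $r=0$. It is regular at $P_1$ and $P_3$ because $\dot L=0$ there. So its residue at $\infty$ vanishes. Write $G=i(G_0+G_1K^{-2}+\dots)$ with $G_0>0$. By (M2) the vanishing of the residue reads $G_0\dot w=2\pi G_1\dot\mu$.

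The parameter $K^{-2}$ is positive on $I_0$. By Lemma \ref{Lm:cut}, moving from $\infty$ into $I_0$ means moving towards $-1$ for the first kind, and away from $-1$ for the second. This gives the sign of $G_1$.
\end{proof}

Let $B=V(\bar I_1)$ for the first kind and $B=\{\thf\}$ for the second. Recall the slope $m$ from \eqref{eq:Riesz}.

\begin{Lm}\label{Lm:cpt}
For every $m_0>0$ there is $C$ such that each regular model with $m\ge m_0$ satisfies $V(H)\cup B\subset\{|z|\le C\}$ and $\operatorname{dist}(V(H),B)\ge1/C$.\hfill$\Box$
\end{Lm}

\begin{proof}
By Lemma \ref{Lm:sing}, the sets $V(\mathcal N\cup H)$ and $B$ lie in $\hf\le\re z\le\thf$. Each is connected and reaches the real axis. On them $v=0$, so the potential in \eqref{eq:Riesz} is at least $m/2$. The supremum of its kernel over $0\le\re z,\re z'\le\thf$ is an integrable function of $\im(z-z')$, and $\nu$ has mass at most $3$. Integrating in $\im z$, we find that the heights of these sets are at most $C/m$. This is the first claim.

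It follows from \eqref{eq:Riesz} that $v\ge\frac m2\re z$ for $|z|\ge C$. In the half-strip $0<\re z<x_*-\hf$ of the quadrant, $v$ is positive and harmonic. By Harnack's inequality, its flux through the part of $V(I)$ bordering this half-strip is at least $m/C$. The flux through either of the two arcs of $I\setminus\{p\}$ equals $\hf-|T(p)|$. Hence $\hf-|T(p)|\ge m/C$.

Suppose that $d=\operatorname{dist}(V(H),B)$ is small and is attained at $z_0\in B$. Let $D_s$ be the disc of radius $s$ about $z_0$. We have $v\le m\re z$, and $v$ vanishes on a continuum of diameter at least $1$ through $z_0$. Beurling's projection estimate gives $v\le Cm\sqrt d$ on $D_{4d}$.

The arc of $V(I)$ between $V(p)$ and $x_*$ is separated from infinity, within the quadrant, by $\{v=0\}\cup\bar D_d$. The flux through its part in $D_{2d}$ is at most $\nu(D_{2d})\le C\sup_{D_{4d}}v$. The flux through the rest obeys the same bound, by Green's formula in the enclosed region with a cut-off function equal to $0$ on $D_d$ and to $1$ outside $D_{2d}$. Thus $m/C\le\hf-|T(p)|\le Cm\sqrt d$.
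\end{proof}

\subsection{Continuation}

We use the mixed boundary value problems of Lemma \ref{Lm:bvp} in the Appendix. A function which changes sign around the hole is called \emph{odd}.

\begin{Prop}\label{Prop:exist}
There is a continuous function $w_*$ on $(0,\infty)$ with $w_*(\mu_0)=w_0$, strictly decreasing on $(0,\mu_0]$ and strictly increasing on $[\mu_0,\infty)$, such that for all $\mu$ outside a countable set there is a regular model with modulus $\mu$ and weight $w_*(\mu)$.\hfill$\Box$
\end{Prop}

\begin{proof}
\emph{Step 1: models of the first kind.} Let $Q=[0,1)\times[0,\pi)$. For $(r,\theta)\in Q$ with $\theta>0$, realize $A$ as the lower half $u$-plane minus the set $|u-e^{-i\theta}|\le r|u-e^{i\theta}|$. Take $O=0$ and $I_0=(-\infty,0)$. Let $T_1\sim\sqrt u$ be the odd function which is real on $(0,\infty)\cup H$ and has constant real part on $I_0$. Let $\tau$ be its continuous branch on $[0,\infty)$, with $\tau\to+\infty$.

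Let $\Omega$ be the open set of parameters where $\tau(0)>0$ and $\min\tau<\tau(0)/2$. By the count in Lemma \ref{Lm:zeros}, $\tau$ has at most one critical point. So on $\Omega$ the equation $\tau=\tau(0)/2$ has exactly two solutions $P_1<P_3$. They determine $I$ and $\Gamma$. Put $L=1+T_1/\tau(0)$.

Let $K$ be the single valued function with $\im K>0$ which is real on $I\cup I_0$ and has constant real part on each of $I_1$, $I_3$ and $H$. Normalize it by $K(P_3)=0$ and $K(P_1)=1$. Then (M1)--(M3) hold.

As $\theta\to0$ the hole shrinks to $u=1$. Then $T_1\to\sqrt u-1$, and $(K,L)$ tends to Lawson's curve. By \eqref{eq:K01}, $\varrho\to K_0(1)<1$. So the set
\[
Z=\{\theta=0\}\cup\{(r,\theta)\in\Omega:\ \varrho\le1\}
\]
is a neighbourhood of the edge $\theta=0$.

We claim that $Z$ is closed in $Q$. Consider a sequence in $Z$ whose limit has $\theta>0$. The numbers $\min\tau=|T_1(p)|$ stay away from zero, since otherwise the limit of $T_1$ would vanish on the limit of the arcs $\mathcal N$. So $\tau(0)>0$ in the limit, and the sequence can leave $\Omega$ only if $I$ shrinks to a point. In that case normalize $K$ by its leading term at $\infty$ instead. Its increment along $I$ tends to zero, while its real part on $H$ has a positive limit. In the original normalization this means $\varrho\to\infty$, which is excluded.

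The closed set $\mathcal V=\p Z\cup(Z\cap\{r=0\})$, with the boundary taken in $Q$, consists of models and of the point $(0,0)$, which represents Lawson's curve. The component of $(0,0)$ in $\mathcal V$ is not compact. Otherwise an arc in $Q\setminus\mathcal V$ would join the edge $\theta=0$ to the edge $r=0$. It would start in $Z$ and avoid $\p Z$, so it would end in $Z\cap\{r=0\}\subset\mathcal V$.

The exceptional models are isolated. Indeed $\varrho(0,\cdot)$ is analytic on each interval of $\Omega\cap\{r=0\}$, and it tends to $K_0(1)$ or to $\infty$ at the left end.

\medskip
\emph{Step 2: models of the second kind.} Now let $Q=[-\hf,1)\times[0,\infty)$. For $(\sigma,t)\in Q$ with $t>0$, realize $A$ as the fourth quadrant of the $L$-plane minus a hole $H$. If $\sigma\le0$, the hole is the point $\thf+\sigma-it$. If $\sigma>0$, it is the segment from $\thf-i(1-\sigma)t$ to $\thf-it$. Take $O=0$, $P_1=\hf$ and $P_3=\thf$.

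Let $T_2\sim iL$ be the odd function which is real on $I\cup I_0\cup H$ and has constant real parts $c_1$ on $I_1$ and $c_3$ on $I_3$. Put $\Psi=c_1+c_3$. Where $\Psi=0$, the proof of Lemma \ref{Lm:zeros} applies to $T_2$ and shows that $c_1\ne0$. If moreover $c_1>0$, then $K=\hf+T_2/(2c_1)$ defines a model.

As $t\to0$ the hole shrinks to the point $L_0=\thf+\min(\sigma,0)$, and $T_2\to\mu_0(K_0-K_0(L_0^2))$. So $\Psi$ extends continuously to $t=0$, with value $\mu_0(1-2K_0(L_0^2))$. By \eqref{eq:K01} it has exactly one zero $(\sigma_0,0)$ on this edge. We have $-\hf<\sigma_0<0$, and $\Psi$ changes sign there. This zero represents Lawson's curve.

On the component of $(\sigma_0,0)$ in $\{\Psi=0\}$ we have $c_1>0$ by continuity. So its other points are models, and by Lemma \ref{Lm:cut} it avoids the edge $\sigma=-\hf$. It is not compact, for otherwise an arc avoiding $\{\Psi=0\}$ would join points of the edge $t=0$ on opposite sides of $\sigma_0$. The exceptional models are isolated, since $\Psi(0,\cdot)$ is analytic and is non-zero for small $t$.

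\medskip
\emph{Step 3: monotonicity.} For each kind we have obtained a closed, connected, non-compact set $\mathcal C\subset Q$. It consists of Lawson's curve and of models, and the regular models are dense in it.

The slope $m$ has infimum zero on $\mathcal C$. Otherwise Lemma \ref{Lm:cpt} would make $\mathcal C$ compact. For the second kind this is immediate. For the first kind, the lemma and a length--area estimate in the $K$-plane keep $r$ away from $1$. They also bound the modulus of the family of arcs which have their ends on $I_0$ and separate $H$ from $I_1\cup I\cup I_3$. This keeps $\theta$ away from $\pi$.

Consequently $\mathcal C$ contains compact connected sets which contain Lawson's curve and reach arbitrarily small $m$. To obtain them, take the component of Lawson's curve in the intersection of $\mathcal C$ with a large compact rectangle of $Q$; it reaches the relative boundary of the rectangle. Let $E$ be the image of such a set under $(\mu,w)$.

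By Proposition \ref{Prop:comp}, regular models with the same modulus have the same weight. So $E$ is the graph of a continuous function away from finitely many values of $\mu$, namely $\mu_0$ and the moduli of the exceptional models. The regular models in $\mathcal C$ lie in a countable union of points and analytic arcs of models. By Lemma \ref{Lm:var}, this function is differentiable off a countable set, with derivative negative for the first kind and positive for the second. It is therefore strictly monotone on each of its finitely many intervals.

The same lemma shows that $E$ has only countably many points above each excluded value. As $E$ is compact and connected, the monotone pieces must join. So $E$ is the graph of a continuous strictly monotone function through $(\mu_0,w_0)$. Letting the rectangles exhaust $Q$, we obtain $w_*$ on $(0,\mu_0]$ from the first kind and on $[\mu_0,\infty)$ from the second.
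\end{proof}

\section{Proof of the main results}\label{Sec:Proof}

\noindent{\bf Proof of Theorem \ref{Th:main}.}
By conformal invariance we may assume that $\bP$ is a conformal immersion of $\mathbb K_\mu$ into $\R^3$. If $\mu$ is outside the countable set of Proposition \ref{Prop:exist}, then Propositions \ref{Prop:adm} and \ref{Prop:comp} give
\begin{equation}\label{eq:final}
W(\bP)\ge2\pi\,w_*(\mu).
\end{equation}

Every immersion is a smooth limit of immersions with such moduli. Indeed, under a normal variation $\vec w$ the first variation of $\mu$ is a non-zero multiple of $\int\vec w\cdot(\p_x^2\bP-\p_y^2\bP)\,|\p_x\bP|^{-2}dx\,dy$. This vanishes for all $\vec w$ only if $x\pm y$ are conformal curvature line coordinates, so only if $\bP$ is isothermic. That is a non-trivial local differential condition, which an arbitrarily small perturbation destroys.

Since $w_*$ is continuous, \eqref{eq:final} holds for every $\mu$. Finally $w_*(\mu)\ge w_0$, with equality only at $\mu_0$, and $2\pi w_0=W(\tau_{1,2})$ by \eqref{eq:Lawson}.\hfill$\Box$

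\medskip
\noindent{\bf Proof of Corollary \ref{Co:band}.}
Glue $\bP$ to its image under the rotation by $\pi$ about the great circle. The tangent planes agree along the circle. So the result is a $C^{1,1}$ immersion of the Klein bottle with energy $2W(\bP)$. It is twisted by \eqref{eq:refl}, since the signs $\varepsilon_0,\varepsilon_1$ depend only on the homotopy class of the frame. Approximate it by smooth immersions in $C^1\cap W^{2,2}$ and apply Theorem \ref{Th:main}.\hfill$\Box$

\section{Appendix}

\subsection{The equation of a model curve}

\noindent{\bf Proof of Lemma \ref{Lm:def}.}
Let $\Theta^c$ be the determinant of Lemma \ref{Lm:det} for the constant potential $\sqrt c$, where $c=\mu w/\pi$. It is a real function of $(X,Y)$, and it vanishes simply on the integer translates of the conic $ab=c$. In the $(X,Y)$-plane this curve is parametrized by $K^2\in\C$.

Near $\infty$, the model and the conic are graphs $L=\lambda(K)$ and $L=\lambda^c(K)$ of odd functions, and $\lambda-\lambda^c=O(K^{-3})$. Fix $X=\cos2\pi K$. On either curve, the points above $X$ which are close to $\infty$ have the parameters $K+n$ with $|K+n|$ large. The remaining points above $X$ are finite in number. The two numbers agree, by the argument principle on a common loop around $\infty$. Define
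\[
\mathcal R(X,Y)=\prod_j\frac{Y-Y_j(X)}{Y-Y_j^c(X)},
\]
where $Y_j$ and $Y_j^c$ are the ordinates of these points on the two curves, matched by $n$ near $\infty$. A factor near $\infty$ equals
\begin{equation}\label{eq:factor}
\frac{\sin\pi(L-\lambda)\,\sin\pi(L+\lambda)}{\sin\pi(L-\lambda^c)\,\sin\pi(L+\lambda^c)}=1+O(|K+n|^{-3}),
\end{equation}
with $\lambda,\lambda^c$ evaluated at $K+n$. So $\mathcal R$ is real and meromorphic on $\C^2$. The function $\Theta_0:=\mathcal R\,\Theta^c$ is entire, and its divisor is the image of $\cY\setminus\{\infty\}$.

Let $b\in R_N$ and $|a|=\delta$. Then $a$ and $b$ stay away from $\Lambda$, so \eqref{eq:factor} is uniform for $|K+n|$ large. We claim that $\mathcal R\to1$ as $N\to\infty$. Along a sequence with $|\im K|\to\infty$, all factors have the form \eqref{eq:factor} and the sum of the errors tends to zero. Along a sequence with $\im K$ bounded we have $Y\to\infty$. Then each factor tends to $1$, and dominated convergence applies.

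In the disc $|a|\le\delta$, the function $\Theta_0$ has only the simple zero $a_0(b)$, and $F$ has only the simple zero $0$. So the divisor is reduced. Statement (i) follows from Lemma \ref{Lm:det} and the maximum principle applied to $\Upsilon^{\pm1}$.

The same argument shows that the quotient of $\omega$ by the corresponding differential $\omega^c$ of the conic tends to $1$ on the loop $b\in R_N$. The two differentials thus have the same winding number there. By continuity in $c$ this is also the winding number of $\omega^0$, which belongs to $F$. None of them has zeros. By the Poincar\'e--Hopf formula, $\omega$ has $2g$ fewer poles inside the loop than $\omega^0$.

The curve $F=0$ is $K^2\mapsto(\cos2\pi K,\cosh2\pi\mu K)$. It is immersed. Its only singularities are ordinary nodes, which identify the parameters $K=\frac j2\pm\frac{ik}{2\mu}$ for $j,k\ge1$. Exactly $N^2$ of them lie inside the loop. This proves (ii).\hfill$\Box$

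\subsection{Mixed boundary value problems}

Divide the unit circle into finitely many \emph{Dirichlet} and \emph{Neumann} arcs, with $\infty$ a common end of one arc of each type. We look for holomorphic functions which are real on the Dirichlet arcs and have constant real part on each Neumann arc. They are to be continuous except at $\infty$, where a leading term of order $|\zeta-\infty|^{-1/2}$ is prescribed. In the \emph{odd} problem the function changes sign around the hole and is real on $H$. In the \emph{single valued} problem it has constant real part on $H$.

\begin{Lm}\label{Lm:bvp}
The odd problem has a unique solution. The single valued problem has a solution, unique up to a real constant. The solutions depend continuously on the marked points and on $r\in[0,1)$, and real analytically on each of the strata $r=0$ and $r>0$.

Suppose that the hole shrinks to a point $z_0\ne\infty$ of a closed Dirichlet arc, with $r$ bounded away from $1$. Let $T_0$ be a solution without hole. Then the single valued solution tends to $T_0$ up to a constant. The odd solution, with a cut shrinking to $z_0$, tends to $T_0-T_0(z_0)$.\hfill$\Box$
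\end{Lm}

\begin{proof}
Subtract a cut-off of the singular term and find the imaginary part by Dirichlet's principle. In the odd case we work with sections of the real line bundle of monodromy $-1$. An odd harmonic function has exactly one odd conjugate, because this bundle has no cohomology on an annulus. In the single valued case the conjugate exists because the flux through $H$ is zero.

Continuous dependence follows from the variational characterization. At $r=0$ one uses that a point has zero capacity, together with the inequality $\int|f|^2\le4\int|\p_\varphi f|^2$ for odd functions on a circle. By reflection, the solutions are abelian integrals on a branched cover of $\cY$, normalized by real linear conditions on the periods. This gives analyticity.

For the last statement, note that $\im T_0$ vanishes on a boundary arc containing or ending at $z_0$. Cutting it off in a small half-disc which contains the hole therefore costs energy $o(1)$. So the imaginary part of the solution differs from $\im T_0$ by energy $o(1)$. By reflection, the solution minus $T_0$ then has oscillation $o(1)$ outside a half-disc of twice the size.

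In the odd case it remains to identify the constant. The half-disc can be chosen comparable in size with the distance from the hole to the boundary, in a conformal half-plane coordinate. Since $r$ stays away from $1$, the Poincar\'e inequality for odd functions is uniform at that scale. The solution has energy $o(1)$ there, so it tends to zero there, and the constant is $-T_0(z_0)$.
\end{proof}

\end{document}
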